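\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\U{{\mathcal U}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Fb{\overline{\mathbb F}}
\def\gr{\mathop{\rm gr}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\ord{\mathop{\rm ord}\nolimits}
\def\ch{\mathop{\rm ch}\nolimits}
\def\Fil{\mathop{\rm Fil}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\spec{\mathop{\rm Spec}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\rem{\refstepcounter{theorem}\paragraph{Remark \thetheorem}}
\def\pf{\medskip\noindent{\bf Proof}\ }
\def\eop{\hfill$\Box$\bigskip}

\begin{document}

\baselineskip=16pt

\centerline{\Large\bf A Mehta-Seshadri Existence Theorem}
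\medskip
\centerline{\Large\bf in Characteristic $p$}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On the complex projective line with marked points, a semistable parabolic
bundle of degree zero with exponents $\alpha$ exists exactly when there are
unitary matrices with these exponents whose product is the identity. In
characteristic $p$, Frobenius pull-back can move a whole moduli space out of
the open Harder-Narasimhan stratum, so the existence of strongly semistable
bundles is a different problem.

We solve this problem for generic rational exponents and all large $p$, in
every rank and for any marked points. A strongly semistable bundle with
exponents $\alpha$ exists if and only if the tame fundamental group has a
representation over $\Fb_p$ with exponents $\alpha$, and if and only if the
unitary problem is solvable for each of $\alpha, p\alpha, p^2\alpha,\ldots$.
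The bundles of such representations are then dense in the moduli space. For
rigid exponents, the result holds for all $p$ prime to their denominators.

We also show that Miyaoka's question on strongly semistable reduction has a
negative answer for parabolic bundles with real weights.
\end{abstract}

\bigskip

\centerline{2020 Math. Subj. Class. : 14H60, 14D20, 14G17, 14H30.}

\bigskip

\noindent{\large\bf 1. Introduction}

\medskip

Let $X$ be the projective line over an algebraically closed field, and let
$D=\{x_1,\ldots,x_s\}\subset X$. Attach to each $x_i$ exponents
$\alpha_{i1},\ldots,\alpha_{ir}\in\R/\Z$. Over $\C$, the theorem of Mehta and
Seshadri says that a semistable parabolic bundle of degree zero with these
exponents exists if and only if the equation
$$A_1A_2\cdots A_s=1$$
has a solution in unitary matrices, with $A_i$ having the eigenvalues
$\exp(2\pi\sqrt{-1}\,\alpha_{ij})$. Let $\U$ be the set of such $\alpha$. It
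was described by explicit linear inequalities by Agnihotri-Woodward [A-W] and
Belkale [Be].

In characteristic $p$, the counterparts of unitary representations are the
representations of the tame fundamental group of $X-D$ in $GL_r(\Fb_p)$. The
associated bundles are strongly semistable, which means that all their
Frobenius pull-backs are semistable. Each iterate of Frobenius defines a
Harder-Narasimhan stratification of the moduli space, as in Shatz [Sh] and
Nitsure [Ni 2]. The general theory does not say whether its semistable
stratum is non-empty, and it often is empty. On the side of representations,
Grothendieck's specialization theorem determines the covers whose group has
order prime to $p$. It does not decide whether covers with a group such as
$SL_r({\mathbb F}_{p^e})$ exist.

Our main result (Theorem \ref{main}) decides both existence questions when
$\alpha$ is rational and generic, and $p$ is large. Here `generic' means that
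no subbundle can have degree zero for numerical reasons. The answer is that a
strongly semistable bundle with exponents $\alpha$ exists if and only if a
tame representation with exponents $\alpha$ exists, and that this happens if
and only if
$$p^n\alpha\in\U\quad\mbox{for all } n\ge 0 .$$
This is a finite list of inequalities. It is independent of the position of
the points, and depends on $p$ only modulo the denominator of $\alpha$. For
rigid exponents the criterion holds for every $p$ prime to that denominator
(Theorem \ref{rigid}).

Necessity is the easy direction. For sufficiency we prove that Frobenius
pull-back is a dominant map of moduli spaces as soon as its source and target
are non-empty. A Frobenius pull-back carries a connection, and so has a
filtration whose graded object is a stable Higgs bundle. If the general
pull-back were unstable, this Higgs bundle would be constant along a curve of
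bundles. We exclude such a curve by computing a degree through an Atiyah
class.

Miyaoka asked whether a semistable bundle on a curve in characteristic zero
has strongly semistable reduction at a dense set of primes ([Mi], Problem
5.4). Brenner [Br] showed that infinitely many primes can fail; see also the
recent examples of Langer [La 2]. We show that for almost all real exponents
every prime fails (Theorem \ref{irrational}). This does not settle Miyaoka's
problem for an individual vector bundle without parabolic structure. Our proof
of the main theorem also gives no explicit bound on $p$.

In rank two with three marked points, the criterion for strong semistability
is contained in Han's theorem on syzygy gaps ([Ha], [Mo]). Three-point covers
with group $PSL_2({\mathbb F}_p)$ were studied by Bouw and Wewers [B-W].
Without parabolic structure, dominance of Frobenius pull-back is known ([Os],
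[M-P]), and Ducrohet and Mehta [D-M] used Hrushovski's theorem to deduce that
periodic bundles are dense. We use their argument in our last step. The
passage from connections to Higgs bundles is due to Simpson [Si 2], and in
characteristic $p$ to Lan-Sheng-Zuo [L-S-Z] and Langer [La 1]. Lemma
\ref{closed} is a form of the closedness of leaves proposed in [Si 2], which
is treated in rank two by analytic methods in [D-S]. The proof of Theorem
\ref{rigid} adapts Katz's proof [Ka] that cohomologically rigid local systems
are rigid.

Section 2 contains the definitions and the necessary condition. Section 3
contains the main theorem, and Section 4 treats rigid and irrational
exponents.

\bigskip

\bigskip

\noindent{\large\bf 2. Parabolic bundles and Frobenius pull-back}

\medskip

Fix $r\ge 2$ and $s\ge 3$. Let $k$ be algebraically closed, let
$X={\mathbb P}^1_k$, and choose the coordinate so that $\infty\notin D$. A
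{\bf parabolic bundle} $E$ is a vector bundle on $X$ with a flag in each fiber
over $D$, the steps of which carry distinct weights in $[0,1)$. If
$e_1,\ldots,e_r$ is a local basis at $x_i$ adapted to the flag, with weights
$a_1,\ldots,a_r$, this structure amounts to the valuation
$$v_i\Big(\sum_j f_je_j\Big)=\min_j\,(\ord_{x_i}f_j+a_j)$$
on rational sections. The {\bf degree} of $E$ is the degree of the vector
bundle plus the sum of all the weights. Subbundles inherit valuations, and
stability, semistability and Harder-Narasimhan filtrations are defined using
this degree.

The classes of the weights in $\R/\Z$ are the {\bf exponents} of $E$; their
order at a given point is immaterial. When $\deg E=0$ they define a point of
the compact connected torus
$$\T=\Big\{\alpha=(\alpha_{ij})\in(\R/\Z)^{rs} : \sum_{i,j}\alpha_{ij}=0\Big\}.$$
A {\bf bundle of type $\alpha$} is a parabolic bundle of degree zero with
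exponents $\alpha$. The set $\U$ of the Introduction is closed in $\T$, and
$\U=-\U$. For $k=\C$, a semistable bundle of type $\alpha$ exists if and only
if $\alpha\in\U$, and stable bundles correspond to irreducible unitary
solutions ([M-S]; see [Bq] for arbitrary genus).

We call $\alpha$ {\bf rational} if it has finite order. We call it
{\bf generic} if
$$\sum_i\sum_{j\in J_i}\alpha_{ij}\ne 0 \quad\mbox{in }\R/\Z$$
whenever $J_1,\ldots,J_s\subset\{1,\ldots,r\}$ have a common size $r'$ with
$0<r'<r$. In that case semistable bundles of type $\alpha$ are stable. For
generic rational $\alpha$, their moduli space $M_\alpha$ is projective ([M-S],
[Yo]). If it is non-empty, it is irreducible of dimension
$$d(\alpha)=1-\chi(\alpha),\qquad
\chi(\alpha)=r^2-\frac12\sum_i\Big(r^2-\sum_a m_{ia}^2\Big),$$
where $m_{ia}$ is the multiplicity of $a$ among the exponents at $x_i$. The
integer $\chi(\alpha)$ is the Euler characteristic of the sheaf of parabolic
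homomorphisms between two bundles of type $\alpha$. If $\alpha$ is generic of
order $N$ and $m$ is prime to $N$, then $m\alpha$ is generic and
$d(m\alpha)=d(\alpha)$.

In characteristic $p$, let $F$ be the absolute Frobenius. The parabolic bundle
$F^*E$ is defined by the valuations
$$v_i\Big(\sum_j f_jF^*e_j\Big)=\min_j\,(\ord_{x_i}f_j+pa_j),$$
which do not depend on the adapted basis. If $E$ has type $\alpha$, then $F^*E$
has type $p\alpha$. We call $E$ {\bf strongly semistable} if $F^{n*}E$ is
semistable for every $n\ge0$.

The following fact is well known, and we include its short proof.

\begin{lemma}\label{numerical}
For any $k$ and $D$, a semistable bundle of type $\alpha$ exists if and only
if $\alpha\in\U$. Hence, if a strongly semistable bundle of type $\alpha$
exists in characteristic $p$, then $p^n\alpha\in\U$ for all $n\ge 0$.
\end{lemma}

\pf Let $\gamma$ record the rank, degree and weights of a parabolic bundle,
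and let $\chi(\gamma,\gamma')$ be the Euler form, which depends only on these
data. The stack of bundles with invariants $\gamma$ is smooth and irreducible,
of dimension $-\chi(\gamma,\gamma)$. Its Harder-Narasimhan stratum with graded
pieces $\gamma_1,\ldots,\gamma_\ell$ is non-empty if and only if each
$\gamma_i$ admits a semistable bundle. Counting extensions shows that its
codimension is then $-\sum_{i<j}\chi(\gamma_i,\gamma_j)$. Exactly one
non-empty stratum has codimension zero. So $\gamma$ admits no semistable
bundle if and only if some non-empty stratum with $\ell\ge2$ has codimension
zero. By induction on the rank, this condition is independent of $k$ and $D$,
and we may test it over $\C$.
\eop

\rem\label{cover}
Let $\alpha$ have order $N$, prime to the characteristic. Let $C$ be the
smooth projective curve $y^N=\prod_i(z-x_i)$, and let $\Gamma\cong\Z/N$ be the
Galois group of $C\to X$. Pull back a bundle $E$ of type $\alpha$ to $k(C)$,
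and take the sections whose valuations are everywhere non-negative. The result
is a $\Gamma$-equivariant vector bundle of degree zero on $C$. The stabilizers
over $D$ act on its fibers by the characters prescribed by $\alpha$, and those
over $\infty$ act trivially. This is an equivalence of categories [Bi], and it
commutes with Frobenius pull-back. We therefore also regard $E$ as a
{\bf $\Gamma$-bundle of type $\alpha$} on $C$. It is semistable if and only if
the underlying bundle on $C$ is so, since the Harder-Narasimhan filtration of
the latter is $\Gamma$-invariant.

As $k$ and $D$ vary, the curves $C$ are the geometric fibers of one smooth
projective family. Its base $B$ is the scheme of $s$ distinct points of the
affine line over $\Z[\zeta_N,1/N]$.

\rem\label{tame}
Let $k$ have characteristic $p$. A {\bf tame representation} is a homomorphism
$\rho:\pi_1(X-D)\to GL_r(k)$ which factors through the group $\Pi$ of a finite
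Galois cover $X'\to X$ that is tamely ramified over $D$. The space
$(k(X')\otimes_kk^r)^\Pi$, with the valuations coming from $X'$, defines a
parabolic bundle $E_\rho$. Its exponents are called the {\bf exponents of
$\rho$}. Explicitly, the inertia group at $x_i$ acts by the inverses of the
characters $g\mapsto g(w^{\alpha_{ij}})/w^{\alpha_{ij}}$, where $w=z-x_i$. As
$E_\rho$ becomes trivial on $X'$, it has degree zero and is strongly
semistable.

Conversely, let $E$ be a $\Gamma$-bundle of type $\alpha$ with an equivariant
isomorphism $\phi:F^{e*}E\to E$, where $e\ge 1$. By Lange and Stuhler [L-S],
the \'etale local solutions of $\phi(F^{e*}\sigma)=\sigma$ form an
${\mathbb F}_{p^e}$-local system $L$ on $C$ with $L\otimes\OO_C=E$. It is
$\Gamma$-equivariant, and the stabilizers over $\infty$ act trivially on its
stalks. So it descends to a tame local system on $X-D$, and $E\cong E_\rho$
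for its monodromy $\rho$.

\rem\label{hodge}
Let $\alpha$ be generic and rational, and write $\Omega=\Omega^1_C$. A
{\bf Hodge system} of type $\alpha$ is a graded $\Gamma$-bundle
$G=\bigoplus G^i$ of type $\alpha$ with equivariant maps
$\theta:G^i\to G^{i-1}\otimes\Omega$. It is {\bf stable} if every subsheaf
other than $0$ and $G$ which is invariant under $\Gamma$ and $\theta$ has
negative degree. By genericity, this is the same as semistability of the Higgs
bundle $(G,\theta)$. A stable Hodge system has only scalar automorphisms, and
its grading has no gaps. We always let the grading begin in degree $0$. The
stable Hodge systems of type $\alpha$ form a stack of finite type over $B$,
since the maximal slope of a semistable Higgs bundle is bounded in terms of
its rank, its degree and the genus [Ni 1].

Let $H$ be a $\Gamma$-bundle of type $\alpha$ with an invariant connection
$\nabla$. A {\bf Hodge filtration} is a finite decreasing filtration of $H$ by
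$\Gamma$-subbundles with $\nabla\Fil^i\subset\Fil^{i-1}\otimes\Omega$. Then
$\nabla$ makes $\gr H$ into a Hodge system. We use the following theorem
([Si 2] in characteristic zero, and [La 1], Theorem 5.5, in any
characteristic): a semistable connection on a smooth projective curve has a
canonically defined filtration, satisfying the above condition on $\nabla$,
whose graded Higgs bundle is semistable. Being canonical, it is
$\Gamma$-invariant. Thus every semistable $(H,\nabla)$ of type $\alpha$ has a
Hodge filtration for which $\gr H$ is stable.

\bigskip

\bigskip

\noindent{\large\bf 3. Existence of strongly semistable bundles}

\medskip

Throughout this section, $\alpha$ is generic and rational. We write $R=k[[t]]$
and $K=k((t))$.

\begin{lemma}\label{closed}
Let $k$ have characteristic zero, and let $G$ be a stable Hodge system on $C$.
Let $H$ be a $\Gamma$-bundle on $C_R$ with an invariant connection relative to
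$R$. Suppose that $H_K$ has a Hodge filtration with an isomorphism of Hodge
systems $\iota:\gr H_K\to G_K$. Then the filtration extends to a filtration of
$H$ by subbundles, and a power of $t$ times $\iota$ is an isomorphism
$\gr H\to G_R$.
\end{lemma}

\pf Intersect the filtration with $H$, and use $\iota$ to regard the resulting
graded sheaf $\G$ as a subsheaf of $G_K$. For $j\in\Z$, let $G_j$ be the image
of $t^{-j}\G\cap G_R$ in $G_R/tG_R=G$. The $G_j$ increase from $0$ to $G$, and
are invariant under $\Gamma$ and $\theta$. Put
$$\delta=\sum_j\deg G_j,$$
which is a finite sum as $\deg G=0$. It suffices to prove that $\delta=0$.
Indeed, by stability each $G_j$ is then $0$ or $G$. For the least $j$ with
$G_j=G$ we have $t^{-j}\G\subset G_R$, and Nakayama's lemma gives equality.

We will find $\delta$ by computing the degree of an auxiliary bundle in two
ways. Cover $C$ by affine open sets $U_0$ and $U_1$. Over $(U_a)_K$, choose a
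splitting $\sigma_a:G_K\to H_K$ of the filtration which induces $\iota^{-1}$;
it need not be equivariant. Write
$$u=\sigma_0^{-1}\sigma_1=1+u_1+u_2+\cdots,\qquad
\sigma_0^{-1}\nabla\sigma_0=\nabla^0+\theta+A_0+A_1+\cdots .$$
Here $u_m$ and $A_m$ are linear and raise the grading by $m$, and $\nabla^0$
is a connection on $G|_{U_0}$, defined over $k$, which preserves the grading.
Let $c\ge1$ bound the orders of the poles in $t$ of $u$, $u^{-1}$ and all the
$A_m$.

For $n>3c$, let $\tau$ be the automorphism of $G_K$ which is $t^{-ni}$ on
$G^i_K$. Then $u$ preserves $\tau G_R$, so the lattices $\sigma_a\tau G_R$
glue to a vector bundle $H_n\subset H_K$ on $C_R$. The $H_n$ increase with
$n$. Multiplying $H$ by a power of $t$ does not change $\delta$, so we may
assume that $\G\subset G_R$ and that $H\subset H_n$ for all these $n$.

Put $S=H_n/H$ and $W=t^{-M}H/H$, where $M$ is large enough that $S\subset W$.
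As an $\OO_C$-module, $W$ is a vector bundle, and $\nabla$ gives a connection
on it. The quotient $W/S$ embeds in $t^{-M'}H_n/H_n$ for some $M'$, so $S$ is
a subbundle. Filtering $G_R/\G$ by powers of $t$ gives the quotients $G/G_j$
for $j\ge0$. Hence
\begin{equation}\label{first}
\deg S=\deg(\tau G_R/\G)=-\delta+n\sum_i i\deg G^i .
\end{equation}

For the second computation, let $\pi:G_K\to G_R$ be the $\OO_C$-linear map
which discards the negative powers of $t$. Through $\sigma_a\tau$ it gives a
projection $\pi_a:H_K\to H_n$ over $U_a$, and so a retraction $W\to S$. Then
$\pi_a\nabla$ is a connection on $S|_{U_a}$. Up to a universal sign, the trace
of $P=(\pi_1-\pi_0)\nabla$ on $S$ is therefore a cocycle representing the
image of $\deg S$ in $H^1(C,\Omega)=k$.

Identify $H_K$ with $G_K$ by $\sigma_0\tau$. Then $H_n=G_R$, $\pi_0=\pi$ and
$\pi_1=v\pi v^{-1}$, where $v=\tau^{-1}u\tau$. Also $\nabla=\nabla^0+A$, and
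$$v=1+O(t^{n-c}),\qquad v^{-1}=1-t^nu_1+O(t^{2n-c}),\qquad
A=t^{-n}\theta+O(t^{-c}).$$
Both projections are the identity on $G_R$, which $\nabla^0$ preserves. So on
$G_R$ we have
$$P=v\,\pi\,(v^{-1}-1)(1-\pi)A .$$
This operator kills both $H$ and $t^nG_R$. Its trace on $S$ thus equals its
trace on $G_R/t^nG_R=\bigoplus_{0\le j<n}t^jG$.

Let $e$ be a local section of $G$, and let $0\le j<n$. Then
$$(1-\pi)A(t^je)=t^{j-n}\theta e+e',$$
where $e'$ has order at least $-c$ in $t$, and $e'=0$ unless $j<c$. The
contribution of $e'$ to $P(t^je)$ has order at least $n-2c>c$, so it does not
affect the coefficient of $t^j$. The expression
$\pi(v^{-1}-1)t^{j-n}\theta e$ has order at least $j-c$, so its product with
$v-1$ has order greater than $j$. Hence the coefficient of $t^j$ in $P(t^je)$
is $-\bar u_1\theta e$, where $\bar u_1$ is the coefficient of $t^0$ in $u_1$.
Summing over $j$, we obtain
$$\tr P=-n\tr(\bar u_1\theta).$$

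As $\bar u_1$ is independent of $n$, there is a constant $\kappa\in k$ with
$\deg S=n\kappa$ in $k$ for all $n>3c$. Comparison with (\ref{first}) for two
consecutive values of $n$ shows that $\delta$ is zero in $k$. The
characteristic being zero, $\delta=0$.
\eop

\begin{lemma}\label{closed p}
There is an integer $p_1(\alpha)$ such that Lemma \ref{closed} also holds in
characteristic $p>p_1(\alpha)$, for every $D$ and every stable $G$ of type
$\alpha$, provided that the special fiber of $(H,\nabla)$ is a semistable
connection.
\end{lemma}

\pf Choose a $B$-scheme $Z$ of finite type carrying a family of stable Hodge
systems of type $\alpha$ in which all of them occur. Let $b$ bound their
maximal slopes. The $\Gamma$-bundles of type $\alpha$ with maximal slope at
most $b$, equipped with an invariant connection, form a stack of finite type
over $B$. It contains the semistable connections by Remark \ref{hodge}. Let
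$Y$ be a smooth atlas of finite type for this stack.

Let $\Phi\to Y\times_BZ$ parameterize the Hodge filtrations on the connection,
together with an isomorphism, taken up to a scalar, of the graded object with
the Hodge system. It is separated and of finite type. Indeed, the filtrations
form a locally closed subscheme of a product of Quot schemes, and the
isomorphisms up to scalars form an open subscheme of the projectivization of
the linear scheme of homomorphisms.

By Lemma \ref{closed} and the valuative criterion, the morphism
$\Phi_z\to Y\times_Bz$ is proper for each point $z\in Z$ of characteristic
zero. The set of $z$ for which it is not proper is constructible ([EGA],
9.6.1), and so lies over finitely many primes. Take $p_1(\alpha)$ larger than
these primes and $N$. A family $(H,\nabla)$ as in the statement lifts to
$Y(R)$ by smoothness. Its generic filtration and $\iota$ give a $K$-point of
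$\Phi_z$, where $z$ corresponds to $G$, and this extends to an $R$-point.
\eop

\begin{lemma}\label{few}
Suppose that $\alpha\in\U$. There is an integer $p_2(\alpha)$ such that in
characteristic $p>p_2(\alpha)$, for every $D$, the moduli space of stable
Hodge systems of type $\alpha$ with $\theta\ne0$ has dimension less than
$d(\alpha)$.
\end{lemma}

\pf These systems form a ${\mathbb G}_m$-gerbe over an algebraic space of
finite type over $B$. As fiber dimension is constructible, it is enough to
prove the inequality for $k=\C$.

Let $M^H$ be the moduli space of stable $\Gamma$-Higgs bundles of type
$\alpha$, that is, of stable strongly parabolic Higgs bundles on $X$. It is a
smooth quasi-projective variety of dimension $2d$, where $d=d(\alpha)$. It has
a symplectic form of weight one for the action of ${\mathbb G}_m$ which scales
$\theta$. By non-abelian Hodge theory ([Si 1], [Ko], [B-B]), it is
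homeomorphic to the character variety of $X-D$ with the semisimple conjugacy
classes defined by $\alpha$. For generic classes, this character variety is
connected when non-empty [H-L-R]. Hence $M^H$ is irreducible.

A stable Hodge system gives a fixed point of $M^H$, from which it can be
recovered. At a fixed point, the symplectic form pairs the tangent weights $w$
and $1-w$. So a fixed component of dimension at least $d$ has only the weights
$0$ and $1$. By the theorem of Bia{\l}ynicki-Birula, the points whose limit at
$0\in{\mathbb A}^1$ lies in such a component form an open set. The Higgs
bundles whose underlying bundle is stable also form an open set, which is
non-empty as $\alpha\in\U$. Their limits lie in the fixed component
$M_\alpha$, on which $\theta=0$. The two open sets must meet. Thus every fixed
component other than $M_\alpha$ has dimension less than $d$.
\eop

Choose $p_0=p_0(\alpha)$ larger than $N$ and than the integers given by these
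two lemmas for the finitely many multiples $m\alpha$ with $m$ prime to $N$.
Let $F_k:C\to C^{(1)}$ denote the relative Frobenius morphism.

\begin{proposition}\label{dominant}
Let $k$ have characteristic $p>p_0$, and let $\beta=m\alpha$ with $m$ prime to
$N$. Suppose that $\beta$ and $p\beta$ belong to $\U$. Then the $E$ for which
$F_k^*E$ is stable form a dense open subset of $M_\beta(C^{(1)})$, and
$E\mapsto F_k^*E$ is a dominant quasi-finite morphism from this subset to
$M_{p\beta}(C)$.
\end{proposition}

\pf By Lemma \ref{numerical}, both moduli spaces are non-empty. They are
irreducible of the same dimension $d$. For $E$ in $M=M_\beta(C^{(1)})$, the
canonical connection on $F_k^*E$ is $\Gamma$-invariant. It is semistable,
since by Cartier descent its invariant subsheaves are pulled back from
subsheaves of $E$. For a stable Hodge system $G$ of type $p\beta$, let
$M[G]\subset M$ be the constructible set of those $E$ for which $F_k^*E$ has a
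Hodge filtration with graded object $G$. By Remark \ref{hodge}, these sets
cover $M(k)$.

We claim that each $M[G]$ is finite. Otherwise, as $M$ is projective, there is
a non-constant morphism from a smooth projective curve $T$ to $M$ which sends
a dense open subset into $M[G]$. By Tsen's theorem, it is induced by a family
$\E$ of stable $\Gamma$-bundles on $C^{(1)}\times T$. Put
$\HH=(F_k\times1)^*\E$. After replacing $T$ by a finite cover, the generic
fiber of $\HH$ has a Hodge filtration with graded object $G_{k(T)}$. Apply
Lemma \ref{closed p} at every point of $T$. The filtration extends to one by
subbundles, and $\gr\HH\cong G\boxtimes L$ for a line bundle $L$ on $T$.
Therefore
$$p\,\ch_2(\E)=\ch_2(\HH)=\deg G\cdot\deg L=0 .$$

Now forget the action of $\Gamma$, and map $T$ to the moduli space of
semistable vector bundles of rank $r$ and degree zero on $C^{(1)}$. The theta
line bundle on that space is ample [Fa], and by Grothendieck-Riemann-Roch its
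degree on $T$ is $-\ch_2(\E)=0$. So the vector bundles $\E_x$, for $x\in T$,
are all S-equivalent. They are polystable, since their socles are
$\Gamma$-invariant of degree zero. Hence they are isomorphic to one vector
bundle $V$. But $V$ has only finitely many $\Gamma$-structures up to
isomorphism. Indeed, these structures form a scheme of finite type, in which
the orbits of ${\rm Aut}(V)$ are open because $H^1(\Gamma,\End V)=0$. So
$T\to M$ is constant, a contradiction which proves the claim.

By the claim and Lemma \ref{few}, the union of the $M[G]$ with $\theta\ne0$ is
a constructible set of dimension less than $d$. A general $E$ therefore lies
in some $M[G]$ with $\theta=0$. Such a $G$ is a stable $\Gamma$-bundle placed
in a single degree, so $F_k^*E\cong G$ is stable. Stability is an open
condition, and the resulting morphism has finite fibers by the claim. It is
dominant since the dimensions agree.
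\eop

\begin{theorem}\label{main}
{\bf (Main Theorem)}
Let $\alpha\in\T$ be generic and rational. There is an integer $p_0(\alpha)$
such that for every prime $p>p_0(\alpha)$, and every set $D$ of $s$ points of
the projective line $X$ over $\Fb_p$, the following are equivalent.

\noindent (a) There is a strongly semistable parabolic bundle of type $\alpha$
on $(X,D)$.

\noindent (b) There is a tame representation $\rho:\pi_1(X-D)\to GL_r(\Fb_p)$
with exponents $\alpha$.

\noindent (c) We have $p^n\alpha\in\U$ for all $n\ge0$.

When these conditions hold, the bundles $E_\rho$ are Zariski dense in
$M_\alpha$.
\end{theorem}

\pf Remark \ref{tame} shows that (b) implies (a), and Lemma \ref{numerical}
shows that (a) implies (c). Assume (c). Then $M_\alpha$ is non-empty, so it is
enough to prove the density statement.

Choose $q=p^f$ such that $q\equiv1\pmod N$ and the $x_i$ lie in
${\mathbb F}_q$. The $q$-Frobenius endomorphism $\varphi$ of $C$ over $\Fb_p$
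commutes with $\Gamma$, and is a composite of $f$ relative Frobenius
morphisms. By (c), Proposition \ref{dominant} applies to each of them. As
$q\alpha=\alpha$, the set $U\subset M_\alpha$ of those $E$ for which
$\varphi^*E$ is stable is dense and open, and $\varphi^*$ defines a dominant
morphism $V:U\to M_\alpha$.

Descend $M_\alpha$, $U$ and $V$ to a finite field, and let $\sigma$ be the
corresponding Frobenius endomorphism of $M_\alpha$. We use Hrushovski's
theorem ([Hr]; see [Va] for a geometric proof): if an irreducible
correspondence on a geometrically irreducible variety over a finite field has
dominant projections, then its intersections with the graphs of the powers of
Frobenius have dense union in it. So the points $E\in U$ with
$V(E)=\sigma^n(E)$ for some $n$ are dense.

For such a point, all the iterates $V^m(E)=\sigma^{nm}(E)$ are defined, since
$\sigma$ preserves $U$ and commutes with $V$. Hence $\varphi^{m*}E\cong E$ for
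some $m\ge1$. Replacing $m$ by a multiple, we may assume that the
$\Gamma$-bundle $E$ is defined over ${\mathbb F}_{q^m}$. Then
$F^{fm*}E\cong\varphi^{m*}E\cong E$. By Remark \ref{tame}, $E\cong E_\rho$ for
a tame representation $\rho$.
\eop

The representations in the theorem are irreducible, as $\alpha$ is generic.
When $p\alpha=\alpha$, condition (c) involves a single unitary problem, and we
get the following.

\begin{corollary}{\bf (Primes congruent to one)}\label{split}
Let $\alpha$ be generic of order $N$, and let $p\equiv1\pmod N$ be
sufficiently large. For any $D$, the group $\pi_1(X-D)$ has a tame
representation over $\Fb_p$ with exponents $\alpha$ if and only if the
fundamental group of the sphere with $s$ punctures has a unitary
representation with exponents $\alpha$. If it has one and $d(\alpha)>0$, it
has infinitely many non-isomorphic ones.
\end{corollary}

\bigskip

\noindent{\large\bf 4. Rigid exponents and irrational exponents}

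\medskip

We call $\alpha$ {\bf rigid} if $d(\alpha)=0$. In this case no lower bound on
$p$ is needed.

\begin{theorem}\label{rigid}
Let $\alpha$ be generic and rigid, of order $N$. Then conditions (a), (b) and
(c) of Theorem \ref{main} are equivalent for every prime $p$ not dividing $N$.
\end{theorem}

\pf Only the implication from (c) to (b) needs proof. Let $\beta=p^n\alpha$,
and let $E$ be a stable $\Gamma$-bundle of type $\beta$. We first show that
$H=F^*E$ is stable. By Cartier descent, every non-zero proper
$\Gamma$-subsheaf of $H$ preserved by the canonical connection has negative
degree.

By (c) and Lemma \ref{numerical}, there is a stable $\Gamma$-bundle $H'$ of
type $p\beta$. Its Atiyah class lies in
$H^1(C,{\mathcal E}nd(H')\otimes\Omega)^\Gamma$, which is dual to
$\End(H')^\Gamma=k$. Its pairing with the identity is $\pm\deg H'=0$. So $H'$
has a connection, which we make invariant by averaging.

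Consider the de Rham complex of ${\mathcal H}om(H,H')$. By Serre duality, the
$\Gamma$-invariant part of its hypercohomology has Euler characteristic
$2\chi(p\beta)=2$. So this part is non-zero in degree $0$ or in degree $2$.
Accordingly there is a non-zero horizontal equivariant map $H\to H'$ or, by
duality, $H'\to H$. Both are stable as $\Gamma$-bundles with connection and
have degree zero, so the map is an isomorphism. Thus $H$ is stable.

Now let $E$ be the stable bundle of type $\alpha$. By induction, every
$F^{n*}E$ is stable. If $p^e\equiv1\pmod N$, then $F^{e*}E\cong E$ because
$M_\alpha$ is a point. Remark \ref{tame} gives (b).
\eop

\rem\label{examples}
Let $r=2$ and $s=3$, with exponents $\pm a_i$ at $x_i$, where
$0\le a_i\le1/2$. Such a point lies in $\U$ when the $a_i$ satisfy the
triangle inequalities and $a_1+a_2+a_3\le1$, and only then. For
$a_1=a_2=a_3=1/5$ and $p\ne5$, a tame representation therefore exists exactly
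when $p\equiv\pm1\pmod 5$.

In rank $r$, take distinct exponents $a_1,\ldots,a_r$ at $x_1$, distinct
exponents $-b_1,\ldots,-b_r$ at $x_2$, and a single non-zero exponent at
$x_3$. These hypergeometric exponents are rigid. When they are generic, they
lie in $\U$ if and only if $\{a_j\}$ and $\{b_j\}$ interlace on $\R/\Z$ [B-H].
So for generic rational exponents of order prime to $p$, a tame representation
exists if and only if $\{p^na_j\}$ and $\{p^nb_j\}$ interlace for all $n$.

\bigskip

By Corollary \ref{split}, Miyaoka's question has a positive answer for the
general bundle with generic rational exponents. Irrational exponents behave in
the opposite way.

\begin{theorem}\label{irrational}
Let $D$ consist of $s\ge3$ rational points of ${\mathbb P}^1_\Q$.

\noindent (1) The set $\U$ has non-empty interior in $\T$. For Haar almost
every $\alpha\in\U$ there is a stable parabolic bundle of type $\alpha$ over
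$\Q$, but there is no strongly semistable bundle of type $\alpha$ in any
positive characteristic.

\noindent (2) Suppose that the closure $T$ of $\Z\alpha$ in $\T$ is connected
and is not contained in $\U$. Then the primes $p$ for which a strongly
semistable bundle of type $\alpha$ exists in characteristic $p$ have density
zero.
\end{theorem}

\pf As $s\ge3$, a general unitary solution of $A_1\cdots A_s=1$ is
irreducible, and each $A_i$ has distinct eigenvalues different from $1$. The
corresponding bundle stays stable under small changes of the weights with the
same sum. So $\U$ has non-empty interior.

Almost every $\alpha\in\U$ is generic, and then a stable bundle of type
$\alpha$ exists over $\C$. Its underlying vector bundle is a sum of line
bundles, so is defined over $\Q$. The stable choices of flags form a non-empty
open subset of a product of flag varieties, and this has a rational point.

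The point with all exponents $1/r$ at $x_1$ and all other exponents zero does
not lie in $\U$. So $\T-\U$ is open and non-empty. Multiplication by $p$ is
ergodic on the torus $\T$, and hence the set of $\alpha$ whose whole forward
orbit lies in $\U$ has measure zero. Taking the union over $p$ and applying
Lemma \ref{numerical} proves (1).

For (2), fix $m\ge1$. A non-trivial character of $T$ takes an irrational value
in $\R/\Z$ at $\alpha$, since $T$ is connected. So the value of a non-trivial
character of $T^m$ at $(p\alpha,\ldots,p^m\alpha)$ is a polynomial in $p$
having an irrational non-constant coefficient. The values of such a polynomial
at the primes are uniformly distributed modulo one, by the theorem of
Vinogradov and Rhin [Rh]. By Weyl's criterion, the points
$(p\alpha,\ldots,p^m\alpha)$ are equidistributed in $T^m$. The closed set
$\U\cap T$ has Haar measure $\lambda<1$ in $T$. By Lemma \ref{numerical}, the
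primes in question have upper density at most $\lambda^m$. As $m$ is
arbitrary, their density is zero.
\eop

For example, (2) applies to the stable bundle of rank two with exponents
$\pm\sqrt2/8$, $\pm\sqrt3/8$ and $\pm\sqrt5/8$ at three points.

\newpage

\centerline{\large \bf References}

\bigskip

\parindent 0pt
\parskip 4pt

[A-W] Agnihotri, S. and Woodward, C. : Eigenvalues of products of unitary
matrices and quantum Schubert calculus. Math. Res. Lett. 5 (1998), 817--836.

[Be] Belkale, P. : Local systems on ${\mathbb P}^1-S$ for $S$ a finite set.
Compositio Math. 129 (2001), 67--86.

[B-H] Beukers, F. and Heckman, G. : Monodromy for the hypergeometric function
${}_nF_{n-1}$. Invent. Math. 95 (1989), 325--354.

[Bq] Biquard, O. : Fibr\'es paraboliques stables et connexions singuli\`eres
plates. Bull. Soc. Math. France 119 (1991), 231--257.

[B-B] Biquard, O. and Boalch, P. : Wild non-abelian Hodge theory on curves.
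Compositio Math. 140 (2004), 179--204.

[Bi] Biswas, I. : Parabolic bundles as orbifold bundles. Duke Math. J. 88
(1997), 305--325.

[B-W] Bouw, I. and Wewers, S. : Stable reduction of modular curves. In
{\it Modular Curves and Abelian Varieties}, Progr. Math. 224, Birkh\"auser
(2004).

[Br] Brenner, H. : On a problem of Miyaoka. arXiv:math/0407475.

[D-S] Dimakis, P. and Schulz, S. : On a conjecture of Simpson. (Preprint,
2024).

[D-M] Ducrohet, L. and Mehta, V.B. : Density of vector bundles periodic under
the action of Frobenius. Bull. Sci. Math. 134 (2010), 454--460.

[EGA] Grothendieck, A. : \'El\'ements de g\'eom\'etrie alg\'ebrique IV,
troisi\`eme partie. Publ. Math. I.H.E.S. 28 (1966).

[Fa] Faltings, G. : Stable $G$-bundles and projective connections.
J. Algebraic Geom. 2 (1993), 507--568.

[Ha] Han, C. : {\it The Hilbert-Kunz function of a diagonal hypersurface.}
Thesis, Brandeis University (1991).

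[H-L-R] Hausel, T., Letellier, E. and Rodriguez-Villegas, F. : Arithmetic
harmonic analysis on character and quiver varieties II. Adv. Math. 234 (2013),
85--128.

[Hr] Hrushovski, E. : The elementary theory of the Frobenius automorphisms.
arXiv:math/0406514.

[Ka] Katz, N.M. : {\it Rigid Local Systems.} Ann. of Math. Studies 139,
Princeton Univ. Press (1996).

[Ko] Konno, H. : Construction of the moduli space of stable parabolic Higgs
bundles on a Riemann surface. J. Math. Soc. Japan 45 (1993), 253--276.

[L-S-Z] Lan, G., Sheng, M. and Zuo, K. : Semistable Higgs bundles, periodic
Higgs bundles and representations of algebraic fundamental groups.
J. Eur. Math. Soc. 21 (2019), 3053--3112.

[L-S] Lange, H. and Stuhler, U. : Vektorb\"undel auf Kurven und Darstellungen
der algebraischen Fundamentalgruppe. Math. Z. 156 (1977), 73--83.

[La 1] Langer, A. : Semistable modules over Lie algebroids in positive
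characteristic. Doc. Math. 19 (2014), 509--540.

[La 2] Langer, A. : Stability of vector bundles and reduction mod $p$.
arXiv:2610.14276.

[M-P] Mehta, V.B. and Pauly, C. : Semistability of Frobenius direct images
over curves. Bull. Soc. Math. France 135 (2007), 105--117.

[M-S] Mehta, V.B. and Seshadri, C.S. : Moduli of vector bundles on curves with
parabolic structures. Math. Ann. 248 (1980), 205--239.

[Mi] Miyaoka, Y. : The Chern classes and Kodaira dimension of a minimal
variety. In {\it Algebraic Geometry, Sendai 1985}, Adv. Stud. Pure Math. 10
(1987), 449--476.

[Mo] Monsky, P. : Mason's theorem and syzygy gaps. J. Algebra 303 (2006),
373--381.

[Ni 1] Nitsure, N. : Moduli space of semistable pairs on a curve. Proc. London
Math. Soc. 62 (1991), 275--300.

[Ni 2] Nitsure, N. : Schematic Harder-Narasimhan stratification. Internat. J.
Math. 22 (2011), 1365--1373.

[Os] Osserman, B. : The generalized Verschiebung map for curves of genus 2.
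Math. Ann. 336 (2006), 963--986.

[Rh] Rhin, G. : Sur la r\'epartition modulo 1 des suites $f(p)$. Acta Arith.
23 (1973), 217--248.

[Sh] Shatz, S.S. : The decomposition and specialization of algebraic families
of vector bundles. Compositio Math. 35 (1977), 163--187.

[Si 1] Simpson, C. : Harmonic bundles on noncompact curves. J. Amer. Math.
Soc. 3 (1990), 713--770.

[Si 2] Simpson, C. : Iterated destabilizing modifications for vector bundles
with connection. Contemp. Math. 522 (2010), 183--206.

[Va] Varshavsky, Y. : Intersection of a correspondence with a graph of
Frobenius. J. Algebraic Geom. 27 (2018), 1--20.

[Yo] Yokogawa, K. : Compactification of moduli of parabolic sheaves and moduli
of parabolic Higgs sheaves. J. Math. Kyoto Univ. 33 (1993), 451--504.

\end{document}
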